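# Rational multisections of elliptic surfaces, degenerating Weierstrass equations and Mordell–Weil groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the points which an elliptic curve $E$ over $\mathbb C(t)$ acquires over all the rational extensions of $\mathbb C(t)$ at once. If $E$ cannot be defined using fewer than $130$ algebraically independent constants, we prove that these points generate a *finitely generated* group. Moreover, the rational multisections of the associated elliptic surface have degree bounded in terms of its height $d$.

Ulmer treated very general $E$, for which there are no such points other than zero, and left the special curves open. Our theorem confines all possible exceptions to families of dimension at most $129$, inside a moduli space of dimension $10d-2$.

The proof degenerates the Weierstrass equation while keeping several fibres fixed, together with all the given points on them. On one component of the limit, a definite proportion of the sheets of the multisections become sections.

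**Contents**

- §1. Introduction
- *Part 1. Weierstrass equations over a non-archimedean disc*
  - §2. Analysis of discs and of their reductions
- *Part 2. Application to rational multisections*
  - §3. The finiteness theorem
  - §4. Moduli of the points on a general fibre
  - §5. Degeneration with fixed fibres
  - §6. Consequences and examples

## 1. Introduction

In this paper we bound the rational curves on an elliptic surface $X\to\mathbb P^1$ with a section, under an assumption on its field of definition only. Let $E$ be its generic fibre over $K=\mathbb C(t)$, with a minimal Weierstrass equation
$$y^2=x^3+A(t)x+B(t),\qquad A,B\in\mathbb C[t].$$
The *height* $d$ is the least integer with $\deg A\le 4d$ and $\deg B\le 6d$. We write $\kappa(E)$ for the least transcendence degree over $\mathbb Q$ of the field generated by the coefficients of $A$ and $B$, among all choices of the equation and of the coordinate $t$.

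Say that $P\in E(\overline K)$ is *of genus zero* if $K(P)$ is a rational function field. Galois orbits of such points correspond to the rational multisections of $X$, and $[K(P):K]$ is the degree of the multisection. Let $G(E)\subset E(\overline K)$ be the group generated by all the points of genus zero.

Our main result, Theorem 3.1, is that **if $\kappa(E)\ge130$, then $G(E)$ is finitely generated, only finitely many fields $K(P)$ occur, and their degrees are bounded in terms of $d$ alone.** In particular, the Mordell–Weil rank stays bounded under all substitutions $t=\varphi(u)$ of rational functions. Nothing is assumed about the singular fibres, the $j$-invariant or the rank of $E$.

#### History of the problem

Cox [Cox] proved that a very general surface of height $d\ge3$ has no non-zero section. Ulmer [Ulm] proved that it has no rational multisection other than the zero section, that is, $G(E)=0$. Other surfaces without such multisections come from a construction of Bogomolov and Tschinkel, recalled in [Ulm, §1].

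Ulmer leaves open what rational base changes can do to special curves. His dimension count [Ulm, §2] suggests that rational multisections of degree $e>1$ occur in codimension $(d-2)(e-1)$, so that large degrees should not occur at all.

For special surfaces, sections were studied by Kloosterman [Klo], and particular towers of extensions by Stiller, Fastenberg and Ellenberg [Sti, Fas, Ell]. We know of no earlier bound which is valid over all rational extensions for the special surfaces treated here.

We do not settle the case $\kappa(E)<130$, which includes all curves over $\overline{\mathbb Q}(t)$. Since $\kappa(E)\le 10d-2$, our theorem has content only for $d\ge14$.

#### Comparison and organization

Part 1 analyzes a Weierstrass equation over a disc. Following the roots of the discriminant through Newton polygons and rescalings is the technique of the explicit stable reduction of elliptic K3 surfaces in [Od, §3]; see also [ABE]. We need it in any height, and we also have to follow the sections.

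In Part 2, §3 reduces the theorem to one proposition. In §4 we show that all the points of genus zero on a general fibre together have transcendence degree at most nine over the data defining that fibre. This is a quantitative form of the infinitesimal method of Ein and Voisin [Ein, Voi], which is also the method of [Ulm]. The estimate does not depend on the degrees of the multisections. It therefore leaves enough parameters for a bend-and-break argument in the spirit of Miyaoka and Mori [MM], which we carry out in §5.

Part 1 works over a non-archimedean field of residue characteristic zero, and Part 2 works over $\mathbb C$.

# Part 1. Weierstrass equations over a non-archimedean disc

## 2. Analysis of discs and of their reductions

### 2.1. Preparation

#### Some notations

- $k$ is an algebraically closed field of characteristic $0$.
- $\mathbb K\supset k$ is a complete, algebraically closed, non-trivially valued non-archimedean field, such that $k$ maps isomorphically onto its residue field.
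- Discs and annuli are Berkovich spaces. Closed discs have radius in $|\mathbb K^*|$.
- For $f=\sum c_js^j$ we put $|f|_r=\max_j|c_j|r^j$.
- $\Delta=4A^3+27B^2$. An equation is *minimal* if there is no point at which $\operatorname{ord}A\ge4$ and $\operatorname{ord}B\ge6$.
- For $a,b\in k$ with $4a^3+27b^2\ne0$, we write $E_{a,b}$ for the curve $y^2=x^3+ax+b$ over $k$.
- An elliptic curve over $k(u)$ is *constant* if it is isomorphic over $k(u)$ to some $E_{a,b}$.

#### Known facts

**(F1)** *If $\bar E/k(u)$ is a non-constant elliptic curve with conductor $\mathfrak n$, then $\bar E(k(u))$ is finitely generated, of rank at most $\deg\mathfrak n-4$, and has at most $25$ torsion points.*

The rank bound follows from the Shioda–Tate formula [Shi]. The torsion bound is in [CP] when $j$ is non-constant. When $j$ is constant there is an additive fibre, and the torsion injects into its component group, which has order at most $4$.

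**(F2)** The following are standard; see [Ber, Ben]. The residue field of a point of $\mathbb P^{1,\mathrm{an}}$ is $k$ or a rational function field over $k$. The preimage of a closed point under the reduction map $\mathbb P^{2,\mathrm{an}}\to\mathbb P^2_k$ is open. If $\varphi\in\mathbb K(z)$ and $\varphi(\infty)=\infty$, then the preimage of a closed disc $D$ has finitely many connected components. Each of them is a closed disc minus finitely many open discs, and is finite over $D$.

### 2.2. Away from the discriminant

**Lemma 2.1.** *Let $A',B'\in\mathbb K[s,s^{-1}]$, and suppose that $\Delta'=4A'^3+27B'^2$ has no zero with $r_0<|s|<r_1$, where $r_0\ge0$. Let $a,b\in k$ satisfy $\Delta_0:=4a^3+27b^2\neq0$. If*
$$\max(|A'-a|_r,\ |B'-b|_r)<1$$
*holds for one $r\in(r_0,r_1)$, then it holds for all $r\in(r_0,r_1)$.*

*Proof.* As $\Delta'$ has no zero in the annulus, the same monomial of $\Delta'$ strictly dominates at every radius. By hypothesis it is the constant term. Hence $|\Delta'-\Delta_0|_r<1$ for all $r$.

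If the conclusion fails, then by continuity the maximum equals $1$ at some $r$. It is attained by a non-constant monomial, so $r=|\lambda|$ for some $\lambda\in\mathbb K^*$. Substitute $s=\lambda u$ and reduce. We get a non-constant morphism from $\mathbb G_{m,k}$ to the curve $4X^3+27Y^2=\Delta_0$. This is impossible, since that curve has genus one. ∎

In particular, suppose that $A',B'$ are polynomials with $(A'(0),B'(0))=(a,b)$. Then $|A'-a|<1$ and $|B'-b|<1$ on every open disc around $0$ which contains no zero of $\Delta'$. The same holds for such a closed disc, because it can be slightly enlarged.

**Lemma 2.2.** *Let $V\subset\mathbb P^{1,\mathrm{an}}$ be a connected open or affinoid domain. Let $A',B'$ be analytic functions on $V$ with $|A'-a|<1$ and $|B'-b|<1$ everywhere, where $a,b$ are as above. Let $Q$ be a point of $y^2=x^3+A'x+B'$ over the field of meromorphic functions on $V$. Then the reduction of $Q(z)$ in $E_{a,b}(k)$ is independent of $z\in V(\mathbb K)$.*

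*Proof.* The point $Q$ gives a morphism $V\to\mathbb P^{2,\mathrm{an}}$, whose composition with the reduction map takes values in the scheme $E_{a,b}$. By (F2) and Lüroth's theorem, the generic point of $E_{a,b}$ is not a value. The fibres over closed points are open, and $V$ is connected. ∎

**Lemma 2.3.** *Let $\varphi:\mathbb P^1\to\mathbb P^1$ have degree $m\ge 1$ over $\mathbb K$. Let $D$ be a closed disc, and let $R$ be the number of critical points of $\varphi$ above $D$, counted with multiplicity. Then at least $m-2R$ components of $\varphi^{-1}(D)$ map isomorphically onto $D$.*

*Proof.* We may assume that $\varphi(\infty)=\infty$ and that $D$ has centre $0$. Let $V=D_0\setminus(D_1\cup\dots\cup D_c)$ be a component as in (F2), of degree $e$ over $D$.

For a rational function $f\neq 0$, let $\sigma_0(f)$ be the exponent of its dominant monomial on a thin annulus just outside $D_0$. Define $\sigma_i(f)$ in the same way just inside $D_i$. If $f$ has no pole in $V$, it has $\sigma_0(f)-\sum_{i\ge1}\sigma_i(f)$ zeros there.

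The function $|\varphi|$ strictly increases on leaving $V$, so every $\sigma_i(\varphi)$ is non-zero. As the residue characteristic is $0$, we get $\sigma_i(\varphi')=\sigma_i(\varphi)-1$ for all $i$. So $V$ contains $e-1+c$ critical points, and this is at least $e/2$ when $e\ge2$. Hence the components of degree at least $2$ have total degree at most $2R$. ∎

### 2.3. Discs which meet the discriminant

Let $E$ be given by a minimal equation with $A,B\in\mathbb K[t]$. Let $D$ be a closed disc with centre $t_0$. Assume that $a=A(t_0)$ and $b=B(t_0)$ lie in $k$, and that $\Delta(t_0)\ne0$. Let $\mathcal M$ be the field of meromorphic functions on $D$. Evaluation at $t_0$, followed by reduction, is a homomorphism
$$\operatorname{sp}:E(\mathcal M)\to E_{a,b}(k).$$

**Proposition 2.4.** *Suppose that $D$ contains $N\ge1$ roots of $\Delta$, counted with multiplicity. Then any subgroup of $E(\mathcal M)$ on which $\operatorname{sp}$ is injective has rank at most $N$, and has at most $25$ torsion points.*

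*Proof.* Let $D'\subset D$ be a closed disc, identified with $|u|\le1$ by an affine coordinate $u$. Suppose that for some $c\in\mathbb K^*$ the polynomials $A/c^4$ and $B/c^6$ have sup norm at most $1$ on $D'$, while $\Delta/c^{12}$ has sup norm $1$. Their reductions $\bar A,\bar B\in k[u]$ then define an elliptic curve $E_{D'}$ over $k(u)$, with discriminant $\bar\Delta$. Reduction for the Gauss norm of $D'$ is a homomorphism
$$\operatorname{red}_{D'}:E(\mathcal M)\to E_{D'}(k(u)).$$
Call such a disc *linked* if it contains a root of $\Delta$ and $\ker\operatorname{red}_{D'}\subset\ker\operatorname{sp}$.

It suffices to find a linked $D'$ with $E_{D'}$ non-constant. Indeed, our subgroup then embeds in $E_{D'}(k(u))$. Since $\deg\bar\Delta\le N$, the conductor of $E_{D'}$ has degree at most $N+2$, and (F1) applies.

**Step 1** (A first linked disc). Let $D_1$ be the smallest closed disc with centre $t_0$ which contains a root of $\Delta$. By Lemma 2.1, we have $|A-a|<1$ and $|B-b|<1$ on the open disc $D_1^-$ with the same centre and radius. So we may take $c=1$.

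Suppose that $Q=(x,y)$ lies in $\ker\operatorname{red}_{D_1}$. Then $|x|>1$ at the Gauss point of $D_1$, and hence on a thin annulus in $D_1^-$. There $Q$ reduces to the origin. Lemma 2.2 gives $\operatorname{sp}(Q)=0$, so $D_1$ is linked.

**Step 2** (Passing through a constant component). Suppose that $D'$ is linked and $E_{D'}$ is constant. Choose a root $\chi\in D'$ of $\Delta$, and take $u$ so that $s:=t-\chi=\lambda u$. Then
$$(\bar A,\bar B)=(a'g^4,\ b'g^6)$$
with $a',b'\in k$ and $g\in k(u)$. As $\bar\Delta$ is a polynomial vanishing at $0$, so is $g$. Normalize it as $g=u^q(1+O(u))$, where $q\ge1$, and put
$$A'=A/(cu^q)^4,\qquad B'=B/(cu^q)^6.$$
Their reductions are regular at $u=0$, with values $a',b'$. Hence
$$\max(|A'-a'|_r,\ |B'-b'|_r)<1\tag{1}$$
for $r$ slightly less than $|\lambda|$.

Let $r_0$ be the largest value of $|\chi'-\chi|$ among the roots $\chi'$ of $\Delta$ with $|\chi'-\chi|<|\lambda|$. By Lemma 2.1, (1) holds for all $r\in(r_0,|\lambda|)$. If $r_0=0$, then $A'$ and $B'$ have no pole at $s=0$, which contradicts minimality at $\chi$. So $r_0=|\lambda'|$ for some $\lambda'\neq 0$. The disc $D''=\{|s|\le r_0\}$ satisfies the norm conditions, with $c(\lambda'/\lambda)^q$ in place of $c$.

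We claim that $D''$ is linked. Let $Q=(x,y)\in\ker\operatorname{red}_{D''}$, and put $x'=x/(cu^q)^2$. Then $|x'|>1$ near the inner end of the annulus $r_0<|s|<|\lambda|$. By Lemma 2.2, this holds at every $\mathbb K$-point of the annulus.

On the other hand, every $k(u)$-point of $E_{a',b'}$ is constant. If $\operatorname{red}_{D'}(Q)\ne0$, then $x/c^2$ therefore reduces to $x_0g^2$ for some $x_0\in k$. So $x'$ has a reduction which is regular at $u=0$, and $|x'|\le1$ near the outer end of the annulus. This is a contradiction. Thus $\operatorname{red}_{D'}(Q)=0$, and so $\operatorname{sp}(Q)=0$.

**Step 3** (Termination). The radius of $D''$ is smaller than that of $D'$, and it is the distance between two roots of $\Delta$. So Step 2 can be repeated only finitely many times. We end at a linked disc whose curve is non-constant. ∎

# Part 2. Application to rational multisections

## 3. The finiteness theorem

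We return to $E$ over $K=\mathbb C(t)$, of height $d$, and write $\kappa=\kappa(E)$.

**Theorem 3.1.** *Suppose that $\kappa\ge130$.*

1. *The group $G(E)$ is finitely generated, of rank $\rho\le7380\,d$. If $\kappa\ge210$, then also*
$$\rho\le\frac{1176\,d}{\kappa-209}.$$
2. *Every point $P$ of genus zero satisfies $[K(P):K]\le1600\cdot3^{\rho^2}$.*
3. *As $P$ runs over the points of genus zero, only finitely many fields $K(P)\subset\overline K$ occur.*

We reduce this to the following statement, which is proved in §5.

**Proposition 3.2.** *Let $n\ge2$ and $\ell\ge1$ be integers with $\kappa\ge11n+\ell$. Let $\eta>0$, and put*
$$\delta=(2+\eta)\left(\frac2n+\Bigl(1-\frac2n\Bigr)\frac1\ell\right).$$
*Let $O_1,\dots,O_q$ be Galois orbits of non-zero points of genus zero, and let $w_\alpha>0$ be weights with $\sum w_\alpha=1$. Then there is a subgroup $G_0\subset E(\overline K)$, of rank at most $12d\delta/\eta$ and with at most $25$ torsion points, such that*
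$$\sum_\alpha w_\alpha\frac{|O_\alpha\cap G_0|}{|O_\alpha|}\ \ge\ 1-2\delta .$$

We also need to know that a small subspace cannot contain a large part of an orbit. The proof is the usual trace argument for vectors in isotropic position (compare [For]).

**Lemma 3.3.** *Let a finite group $\Gamma$ act linearly on a real vector space. Let $V_\alpha$ be the span of the orbits of vectors $v_1,\dots,v_\alpha$, with $V_0=0$, and put $\rho_\alpha=\dim V_\alpha/V_{\alpha-1}$. For a subspace $U$, let $p_\alpha$ be the proportion of $\gamma\in\Gamma$ with $\gamma v_\alpha\in U$. Then $\dim U\ge\sum_\alpha p_\alpha\rho_\alpha$.*

*Proof.* Let $U_\alpha$ be the image of $U\cap V_\alpha$ in $V_\alpha/V_{\alpha-1}$. Since $\dim U\ge\sum\dim U_\alpha$, it suffices to treat one vector $v$ whose orbit spans the whole space $V$.

The tensor $\sum_\gamma\gamma v\otimes\gamma v$ is positive definite and invariant. So there is an invariant inner product for which it is the identity operator. Taking traces gives $|\gamma v|^2=\dim V/|\Gamma|$. If $\pi$ is the orthogonal projection onto $U$, then
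$$\dim U=\sum_\gamma|\pi(\gamma v)|^2\ge p\dim V,$$
where $p$ is the proportion of $\gamma$ with $\gamma v\in U$. ∎

*Proof of Theorem 3.1, assuming Proposition 3.2.*

**Step 1** (Rank). Take finitely many orbits $O_\alpha$ of points of genus zero, each of which enlarges the span of the preceding ones in $E(\overline K)\otimes\mathbb R$. Let $\rho_\alpha>0$ be the increments of the dimension, and let $\rho'=\sum\rho_\alpha$.

Apply Proposition 3.2 with $w_\alpha=\rho_\alpha/\rho'$, and apply Lemma 3.3 to the span of $G_0$. We get
$$(1-2\delta)\rho'\le 12d\delta/\eta .\tag{2}$$
For $(n,\ell,\eta)=(10,20,1/20)$ we have $11n+\ell=130$ and $\delta=0.492$. Then (2) gives $\rho'\le7380\,d$.

If $\kappa\ge210$, take $n=\lfloor\kappa/14\rfloor\ge15$, $\ell=3n$ and $\eta=1$. Then $\delta<7/n$, so
$$\rho'\le \frac{84d}{n-14}\le\frac{1176\,d}{\kappa-209}.$$
The orbits were arbitrary, so the same bounds hold for $\rho=\dim G(E)\otimes\mathbb Q$.

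**Step 2** (Degree). Apply Proposition 3.2 to a single orbit $O$, with $(n,\ell,\eta)=(10,20,1/20)$. Then $|O\cap G_0|\ge0.016\,|O|$.

The Galois group acts on $G(E)\otimes\mathbb Q$ through a finite group. By Minkowski's lemma this group embeds in $\mathrm{GL}_\rho(\mathbb Z/3)$. So $O$ has at most $3^{\rho^2}$ classes modulo torsion. Each class meets $G_0$ in at most $25$ points. Hence $0.016\,|O|\le25\cdot3^{\rho^2}$, which proves assertion 2.

**Step 3** (Finiteness). Choose a finite extension $L/K$ such that $G(E)\cap E(L)$ spans $G(E)\otimes\mathbb Q$. Let $\Sigma\subset\mathbb P^1$ consist of the branch points of $L/K$ and the places of bad reduction of $E$.

Every point $P$ of genus zero has a multiple $NP\in E(L)$ with $N\ge 1$. Multiplication by $N$ is étale over the places of good reduction, so $K(P)/K$ is unramified outside $\Sigma$. There are only finitely many such extensions of bounded degree. This proves assertion 3.

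Call these fields $K_1,\dots,K_s$. By Lüroth's theorem, $G(E)=\sum_i E(K_i)$. Each $E(K_i)$ has finite rank, so $E$ is not constant over $K_i$. By (F1), each $E(K_i)$ is finitely generated, and hence so is $G(E)$. ∎

## 4. Moduli of the points on a general fibre

Let $F\subset\mathbb C$ be an algebraically closed field of finite transcendence degree which contains the coefficients of $A$ and $B$. Put $W=\operatorname{Der}_{\mathbb Q}(F)$. We extend each $\partial\in W$ to $\overline{F(t)}$ by $\partial t=0$.

**Lemma 4.1.** *Let $\xi=\sum_{\nu=0}^at^\nu\partial_\nu$ with $\partial_\nu\in W$. Suppose that $\xi A=\xi B=0$ and $a\le d-2$. Then $\xi x=0$ for every point $(x,y)\in E(\overline{F(t)})$ of genus zero.*

*Proof.* If $y=0$, then $x$ is algebraic over $\mathbb Q(A,B)$, and the claim is clear. Otherwise, let $C\cong\mathbb P^1_F$ be the smooth curve with function field $F(t,x,y)$. We show that the differential
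$$\theta=\xi(x)\,dt/y$$
is regular on $C$, and therefore zero.

**Step 1** (Lifting $\xi$ to the surface). As $\xi$ kills $t$, $A$ and $B$, it extends to a derivation $\xi_X$ of the structure sheaf of the projective Weierstrass model over $\mathbb A^1_F$, killing the coordinates $x,y$. By minimality, this model has only rational double points.

At such a point, every derivation preserves the maximal ideal. Otherwise Zariski's lemma [Mat, Theorem 30.1] would write the completed local ring as $S[[s]]$. Then $S$ would be normal of dimension one, and the point would be regular.

So $\xi_X$ lifts through the successive blow-ups of singular points to the minimal resolution $X^\circ$. The form $\omega=dx\wedge dt/y$ is regular on $X^\circ$.

**Step 2** (Points above $\mathbb A^1$). Let $z$ be a parameter at a point of $C$ above $\mathbb A^1$, and let $f:\operatorname{Spec}F[[z]]\to X^\circ$ be the induced map. Let $\partial_\nu'$ be the derivation of $F((z))$ which applies $\partial_\nu$ to the coefficients. Put $\xi'=\sum t(z)^\nu\partial'_\nu$.

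The derivation $v=\xi'\circ f^*-f^*\circ\xi_X$ takes values in $F[[z]]$ and kills $F$. So it is a regular section of $f^*T_{X^\circ/F}$, with $v(t)=\xi't$ and $v(x)=\xi'x$. Writing $t_z,x_z$ for the derivatives in $z$, we obtain
$$\omega(v,f_*\partial_z)=\frac{\xi'(x)\,t_z-\xi'(t)\,x_z}{y}\in F[[z]].$$

The derivation $\xi'-(\xi'(t)/t_z)\,\partial_z$ agrees with $\xi$ on $F(t)$, and hence on the algebraic extension $F(C)$. So the displayed quantity equals $\xi(x)t_z/y$, and $\theta$ is regular at our point.

**Step 3** (Points above $\infty$). Put $\tilde t=1/t$, $\tilde x=x/t^{2d}$, $\tilde y=y/t^{3d}$ and $\tilde\xi=t^{-a}\xi$. Then $\tilde\xi$ is polynomial in $\tilde t$, and it kills $A/t^{4d}$ and $B/t^{6d}$. So Steps 1 and 2 apply in the second chart. Finally,
$$\theta=-\,\tilde t^{\,d-2-a}\ \tilde\xi(\tilde x)\,d\tilde t/\tilde y,$$
which is regular above $\tilde t=0$ because $a\le d-2$. ∎

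**Proposition 4.2.** *Suppose that $\kappa\ge23$. Then the subfield of $\overline{F(t)}$ generated by $t$, $A(t)$, $B(t)$ and the coordinates of all non-zero points of genus zero in $E(\overline{F(t)})$ has transcendence degree at most $12$ over $\mathbb Q$.*

*Proof.* The polynomials $A,B$ have $10d+2$ coefficients, so $d\ge3$. On $\mathbb P^1_F$ consider the vector bundle
$$M=\ker\bigl(W\otimes_F\mathcal O\to\mathcal O(4d)\oplus\mathcal O(6d)\bigr),\qquad\partial\mapsto(\partial A,\partial B).$$
Write $M=\bigoplus_j\mathcal O(-a_j)$, with $a_j\ge0$. The sum $\sum a_j$ is the degree of the image sheaf, so it is at most $10d$.

The rank of $M$ is at least $\dim W-2$. The number of $j$ with $a_j=0$ is $h^0(M)$. This is the dimension of the space of derivations which kill all the coefficients of $A$ and $B$, so it is at most $\dim W-\kappa$. Hence at least $\kappa-2$ of the $a_j$ are positive.

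Let $r$ be the number of $j$ with $a_j\ge d-1$. Then $r(d-2)+\kappa-2\le10d$, that is,
$$r(d-2)\le10(d-2)+22-\kappa .$$
Therefore $r\le9$.

The $j$-th summand of $M$ is generated over $\mathbb A^1$ by a derivation $\xi_j$ which is polynomial of degree at most $a_j$ in $t$. These $\xi_j$ form a basis of the derivations of $\overline{F(t)}$ over $\mathbb Q(t,A,B)$. By Lemma 4.1, all but at most $r$ of them vanish on our subfield. So the subfield has transcendence degree at most $9$ over $\mathbb Q(t,A,B)$. ∎

## 5. Degeneration with fixed fibres

### 5.1. Choosing a disc of small mass

Let $T$ be a smooth projective curve over an algebraically closed field $k$, and let $t_1,\dots,t_n\in k$ be distinct, with $n\ge2$. For a closed point $\tau\in T$ and an integer $\nu\ge1$, put
$$D(i,\tau,\nu)=\{b\in k(T):\operatorname{ord}_\tau(b-t_i)\ge\nu\}.$$

**Lemma 5.1.** *Let $\mu=\sum\mu_b[b]$ be a positive measure supported on a finite subset of $k(T)\setminus\{t_1,\dots,t_n\}$, of total mass at most $S$. Suppose that the support contains a non-constant function, and that $\mu_b\le\varepsilon$ for every non-constant $b$. Then some $D=D(i,\tau,\nu)$ satisfies*
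$$0<\mu(D)\le\frac{2S}n+\Bigl(1-\frac2n\Bigr)\varepsilon .$$

*Proof.* Let $h(b)$ be the number of poles of $b$, with multiplicity, and put $H=\sum\mu_bh(b)>0$. For each $i$, the function $b-t_i$ has $h(b)$ zeros. So $b$ lies in $D(i,\tau,\nu)$ for exactly $n\,h(b)$ triples $(i,\tau,\nu)$. Summing over all triples gives
$$\sum\mu(D)=nH.$$

Now let $b\ne b'$. At a given $\tau$, at most one of the functions $b-t_i$ vanishes. If $b$ and $b'$ both lie in $D(i,\tau,\nu)$, then $\operatorname{ord}_\tau(b-b')\ge\nu$. So this happens for at most $h(b-b')\le h(b)+h(b')$ triples. Therefore
$$\sum\mu(D)^2\le\sum_{b\ne b'}\mu_b\mu_{b'}\bigl(h(b)+h(b')\bigr)+n\sum_b\mu_b^2h(b)\le\bigl(2S+(n-2)\varepsilon\bigr)H.$$
Comparing the two sums proves the lemma. ∎

### 5.2. Proof of Proposition 3.2

Choose $F$ as in §4, large enough that all the $O_\alpha$ lie in $E(\overline{F(t)})$. Let $G$ be the group generated by these orbits. Put $m_\alpha=|O_\alpha|$, and let $\varphi_\alpha:C_\alpha\cong\mathbb P^1_F\to\mathbb P^1_F$ be the normalized multisection, which has degree $m_\alpha$.

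**Step 1** (The measure). Let $R_\alpha$ be the push-forward of the ramification divisor of $\varphi_\alpha$. It has degree $2m_\alpha-2$. Regard the following divisor, restricted to $\mathbb A^1(F)$, as a measure:
$$\mu=\sum_\alpha\frac{w_\alpha}{m_\alpha}R_\alpha+\frac\eta{12d}\operatorname{div}(\Delta).$$
Its total mass is less than $2+\eta$. Call $b\in F$ *heavy* if $\mu_b>(2+\eta)/\ell$. There are at most $\ell-1$ heavy points.

**Step 2** (The constants). Choose $t_1,\dots,t_n\in\mathbb C$ algebraically independent over $F$. Let $\Omega$ be the algebraic closure of $F(t_1,\dots,t_n)$. Choose $F$-embeddings
$$\sigma_i:\overline{F(t)}\to\Omega,\qquad t\mapsto t_i .$$
Let $k_0\subset\Omega$ be the algebraic closure of the field generated by the following:

- the heavy points;
- the numbers $t_i$, $A(t_i)$ and $B(t_i)$, for all $i$;
- the coordinates of the points $\sigma_i(P)$, for all $i$ and all $P\in\bigcup O_\alpha$.

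Since $\kappa\ge11n+\ell\ge23$, Proposition 4.2 gives
$$\operatorname{trdeg}_{\mathbb Q}k_0\le12n+\ell-1<\kappa+n .$$
The $t_i$ and the coefficients of $A,B$ generate a field of transcendence degree at least $\kappa+n$. So some coefficient does not lie in $k_0$.

Complete this coefficient to a transcendence basis of $\Omega/k_0$. Let $k$ be the algebraic closure of the field generated over $k_0$ by the other members of the basis. Then $\operatorname{trdeg}_k\Omega=1$, and the pair $(A,B)$ is not defined over $k$. On the other hand, the fibres $E_i=E_{A(t_i),B(t_i)}$ are elliptic curves over $k$, and
$$\sigma_i:G\to E_i(k)\quad\text{is injective.}\tag{3}$$

**Claim 5.2.** *Some root of $\Delta$ does not lie in $k$.*

Suppose that all the roots lie in $k$. Take any non-trivial absolute value on $\Omega$ which is trivial on $k$, and pass to the completion. The open unit disc around $t_1$ contains no root of $\Delta$. By Lemma 2.1, all Taylor coefficients of $A$ and $B$ at $t_1$ have absolute value at most $1$. As this holds for every such absolute value, they all lie in $k$. This contradiction proves the claim.

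**Step 3** (The disc). By the claim, the support of $\mu$ generates over $k$ the function field of a smooth projective curve $T$. The support contains no $t_i$, and its non-constant members are not heavy. Lemma 5.1, with $S=2+\eta$ and $\varepsilon=(2+\eta)/\ell$, provides a triple $(i,\tau,\nu)$.

Extend $\operatorname{ord}_\tau$ to $\Omega$, and let $\mathbb K$ be the completion. Its residue field is $k$. The closed disc $D=\{\operatorname{ord}_\tau(t-t_i)\ge\nu\}$ over $\mathbb K$ satisfies
$$0<\mu(D)\le\delta .\tag{4}$$
We are now in the setting of §2.3, with $t_0=t_i$.

**Claim 5.3.** *The disc $D$ contains a root of $\Delta$.*

Suppose not. By (4), $D$ contains a branch point of some $\varphi_\alpha$. So $\varphi_\alpha^{-1}(D)$ has a component $V$ of degree at least $2$. As $t_i$ is not a branch point, $V$ contains two distinct preimages of $t_i$.

By (3), the tautological point of $E$ over $C_\alpha$ takes distinct values in $E_i(k)$ at these two preimages. But $C_\alpha$ is a projective line, so Lemmas 2.1 and 2.2 show that the reduction of this point is constant on $V$. This contradiction proves the claim.

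**Step 4** (The subgroup). As $t_i$ is transcendental over $F$, Taylor expansion embeds $F(t)$ in $\mathbb K[[t-t_i]]$. By Hensel's lemma, this extends to an embedding
$$\iota:\overline{F(t)}\to\mathbb K[[t-t_i]]$$
whose constant term is $\sigma_i$. Regard the field $\mathcal M$ of meromorphic functions on $D$ as a subfield of $\mathbb K((t-t_i))$, and put
$$G_0=\{P\in G:\ \iota(P)\in E(\mathcal M)\}.$$
On $G_0$ we have $\operatorname{sp}\circ\,\iota=\sigma_i$, which is injective by (3). By (4), $D$ contains at most $12d\delta/\eta$ roots of $\Delta$. Claim 5.3 and Proposition 2.4 show that $G_0$ has rank at most $12d\delta/\eta$, and has at most $25$ torsion points.

The points $P\in O_\alpha$ correspond to the $m_\alpha$ preimages of $t_i$ in $C_\alpha$. The germ $\iota(P)$ is the tautological point composed with the local inverse of $\varphi_\alpha$ at the corresponding preimage. If that preimage lies in a component of $\varphi_\alpha^{-1}(D)$ which maps isomorphically onto $D$, then $P\in G_0$.

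Lemma 2.3 therefore gives $|O_\alpha\cap G_0|\ge m_\alpha-2R_\alpha(D)$. Hence
$$\sum_\alpha w_\alpha\frac{|O_\alpha\cap G_0|}{m_\alpha}\ge1-2\mu(D)\ge1-2\delta .$$
This proves Proposition 3.2, and with it Theorem 3.1. ∎

## 6. Consequences and examples

**Corollary 6.1.** *If $\kappa(E)\ge130$, then for every non-constant $\varphi\in\mathbb C(u)$ the curve*
$$y^2=x^3+A(\varphi(u))\,x+B(\varphi(u))$$
*has rank at most $7380\,d$ over $\mathbb C(u)$. Moreover, the group of points of $E$ over any increasing union of finite rational extensions of $K$ is finitely generated.*

*Proof.* All these groups embed in $G(E)$. ∎

**Corollary 6.2.** *For each $d\ge 3$ there is a number $e_0(d)$ with the following property. Let $Z$ be an irreducible subvariety of the moduli space [Mir] of elliptic surfaces of height $d$ with a section. If the very general member of $Z$ has a rational multisection of degree greater than $e_0(d)$, then $\dim Z\le129$.*

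*Proof.* The moduli space is defined over $\mathbb Q$. The coordinates of a very general point of $Z$ generate a field of transcendence degree at least $\dim Z$. So the corresponding curve has $\kappa\ge\dim Z$, and we apply Theorem 3.1. ∎

**Corollary 6.3.** *Let $Y\to\mathbb P^1$ be a projective, relatively minimal elliptic surface, possibly without a section. If the Jacobian $E$ of its generic fibre has $\kappa(E)\ge130$, then $K_Y\cdot C$ is bounded as $C$ runs over the rational curves in $Y$.*

*Proof.* A divisor of degree $N>0$ on the generic fibre defines a finite map of degree $N^2$ from that fibre to $E$. It sends a rational multisection of degree $m$ to one of degree at least $m/N^2$. So $m$ is bounded by Theorem 3.1. Finally, $K_Y$ is numerically proportional to a fibre. ∎

#### Explicit examples

The cross-ratios of the positions of the singular fibres are algebraic over any field of definition. So $\kappa(E)\ge130$ as soon as $133$ singular fibres lie over algebraically independent numbers.

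**Example 6.4** (Twists). Let $p_1,\dots,p_{133}$ be distinct primes. The numbers $e^{\sqrt{p_i}}$ are algebraically independent, by the Lindemann–Weierstrass theorem. So Theorem 3.1 applies to the quadratic twist by $\prod_i(t-e^{\sqrt{p_i}})$ of any elliptic curve over $\overline{\mathbb Q}(t)$, including a constant one.

**Example 6.5** (Base changes). Let $E_1/\mathbb C(t)$ be any non-constant elliptic curve. Theorem 3.1 applies to its pull-back by a very general rational function of degree at least $133$. The rank of this pull-back is at least that of $E_1$, and it stays bounded under all further rational base changes.

**Example 6.6** (Infinitely many rational bisections). Consider
$$y^2=x^3+A(t)x+tR(t)^2,$$
where $A$ and $R$ are very general of degrees $4d$ and $3d-1$. There are $7d+1$ parameters, and changes of equation depend on four. So $\kappa\ge7d-3$, which is at least $130$ for $d\ge19$.

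The point $P=(0,\sqrt t\,R)$ is of genus zero. Since $x(2P)=A^2/(4tR^2)$, the point $2P$ meets the zero section in a smooth fibre, so $P$ has infinite order. Its multiples give infinitely many rational bisections. Thus finiteness can hold only modulo the group law, as in Theorem 3.1.

**Remark 6.7.** Some hypothesis on $E$ is needed, since a rational elliptic surface has rational multisections of unbounded degree. We do not claim that $130$ is optimal. Ulmer's dimension count suggests that the degree bound should hold whenever $d\ge3$. Our method needs transcendental parameters in order to degenerate the surface, and it gives nothing over $\overline{\mathbb Q}$.
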